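# The quasi-isometry and commensurability problems for hyperbolic groups are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a hyperbolic group $G_*$ such that no algorithm decides whether a given hyperbolic group is quasi-isometric to $G_*$, is commensurable with $G_*$, or has boundary homeomorphic to $\partial G_*$. No algorithm computes the dimension of the boundary of a hyperbolic group, decides whether the boundary is a Menger curve, or decides whether its second Čech cohomology group vanishes. This gives a negative answer to a question of Epstein. We also show that no algorithm decides whether a hyperbolic group splits over a quasiconvex subgroup. All of this holds for torsion-free, one-ended, virtually special groups.

## 1. Introduction

Groups are given to algorithms by finite presentations. Two groups are *commensurable* if they have isomorphic subgroups of finite index. Finite groups count as virtually cyclic, and actions on trees have no inversions.

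### 1.1. Previous results

How much of the geometry of a hyperbolic group $G$ can be computed? The main positive results are these.

- The isomorphism problem is solvable (Sela [Sel], Dahmani–Guirardel [DGu]).
- The number of ends is computable, so one can decide whether $\partial G$ is connected (Gerasimov; see Dahmani–Groves [DGr]).
- Splittings over two-ended subgroups can be detected, and the JSJ decomposition can be computed (Barrett [Ba1], Touikan [To]).
- For $G$ one-ended and $H$ quasiconvex, the number of ends $e(G,H)$ is computable (Vonseel [Vo]). If the number of filtered ends $\tilde e(G,H)$ is finite, one can compute it and decide whether $H$ is associated with a splitting (MacManus [Mac]).

Here $H$ is *associated with a splitting* if $G$ splits over a subgroup $C$ such that $C\cap H$ has finite index in both $C$ and $H$.

Epstein asked whether the Čech cohomology of $\partial G$ is computable [Be, Ba2]. Barrett [Ba2] solved a relative version for line patterns in free groups: he computed finite module presentations of the cohomology and decided whether it vanishes.

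The known negative results concern subgroups and rank [Ri, BMS], properties (T) and FA [BO], and largeness and representations [BW]. By [BW], the recent construction of a hyperbolic group that is not residually finite [OAI] also makes the existence of nontrivial finite quotients undecidable; we do not use this. A class of finitely presented groups with solvable isomorphism problem and unsolvable commensurability problem was constructed in [ALM]. To our knowledge, each problem in Corollary B below was open for hyperbolic groups.

### 1.2. New results

Fix disjoint recursively enumerable sets $S,S'\subset\mathbb N$ that are *recursively inseparable*: no recursive set contains $S$ and is disjoint from $S'$.

**Theorem A.** *There are a group $G_*$ and a computable sequence of finite presentations of groups $G_n$, all torsion-free, one-ended, hyperbolic and virtually special, with the following properties.*

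1. *$\operatorname{cd}G_*=3$, $\dim\partial G_*=2$ and $\check H^2(\partial G_*;\mathbb Z)\neq0$. Moreover, $\check H^1(\partial G_*;\mathbb Z)$ is not finitely generated as a $\mathbb ZG_*$-module.*
2. *If $n\in S$, then $\operatorname{cd}G_n=2$ and $\partial G_n$ is the Menger curve.*
3. *If $n\notin S$, then $G_n$ and $G_*$ act properly and cocompactly on the same connected locally finite graph. In particular they are quasi-isometric.*
4. *If $n\in S'$, then $G_n$ and $G_*$ are commensurable.*

**Corollary B.** *None of the following properties of a torsion-free, one-ended, virtually special hyperbolic group $G$ is decidable.*

1. *$G$ is quasi-isometric to $G_*$.*
2. *$G$ is commensurable with $G_*$.*
3. *$\partial G$ is homeomorphic to $\partial G_*$.*
4. *$\partial G$ is the Menger curve.*
5. *$\dim\partial G=1$, or equivalently $\operatorname{cd}G=2$.*
6. *$\check H^2(\partial G;\mathbb Z)=0$, or equivalently $H^3(G;\mathbb ZG)=0$.*

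*Properties 1 and 3 are not even semidecidable.*

*Proof.* Each property separates the groups $G_n$ with $n\in S$ from those with $n\in S'$. Properties 1 and 3 hold for $G_n$ exactly when $n\notin S$, and $\mathbb N\setminus S$ is not recursively enumerable. ∎

So both conclusions of Barrett's theorem fail for boundaries of hyperbolic groups. The cohomology need not have a finite module presentation, and its vanishing is undecidable. We do not address the special case of recognising the cohomology of $S^2$.

The second theorem concerns the problems studied in [Mac].

**Theorem C.** *The following problems are undecidable for torsion-free, one-ended, virtually special hyperbolic groups $G$.*

1. *Does $G$ split over some quasiconvex subgroup?*
2. *Given generators of a quasiconvex subgroup $H$, is $H$ associated with a splitting?*
3. *Given generators of a quasiconvex subgroup $H$ with $\tilde e(G,H)\in\{1,\infty\}$, which value occurs?*

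Part 3 confirms a suggestion in [Mac, §4.4].

Part 2 shows that [Mac, Theorem 1.3] is incorrect as stated. That theorem asserts decidability whenever $H$ is residually finite, and our groups are residually finite. The gap is in the proof of [Mac, Proposition 2.27]. There it is inferred from $H\ne\operatorname{Comm}_G(H)$ that $H$ has several orbits on the edges at a vertex stabilised by $\operatorname{Comm}_G(H)$. But a proper subgroup can be transitive on those edges. Our result does not conflict with [Mac, Theorem 5.6], which assumes $\tilde e(G,H)<\infty$.

### 1.3. Method

We glue a surface-like complex from identical pieces, indexed by a hyperbolic group, using a periodic pattern of twists. We arrange that orientability of this complex is undecidable. A reflection construction turns the complex into a hyperbolic group.

If the complex is orientable, the twists can be undone by flipping pieces. This gives a quasi-isometry, and it gives a commensuration if the flips are periodic. If no component is orientable, the top cohomology vanishes and the dimension drops.

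We use Rips's construction [Ri] and a form of Davis's reflection group trick [Da]. The use of torsion in the cohomology of a Coxeter nerve goes back to Bestvina–Mess [BM] and Dranishnikov. Encoding counter machines while controlling finite quotients follows Gurevich, Slobodskoi and Kharlampovich (see [KMS]), and recording the history of a computation is the device of Lecerf and Bennett. The matrix group in §3 is modelled on P. Hall's centre-by-metabelian groups. The relators that force property FA in §6 follow an idea of Pride.

We use two results about boundaries.

- **Bestvina–Mess [BM].** If $G$ is torsion-free and hyperbolic, then $\dim\partial G=\operatorname{cd}G-1$, and $\check H^i(\partial G;\mathbb Z)\cong H^{i+1}(G;\mathbb ZG)$ as modules for $i\geq1$.
- **Kapovich–Kleiner [KK].** If a hyperbolic group has one-dimensional boundary and does not split over a virtually cyclic subgroup, then its boundary is a Menger curve, a Sierpiński carpet or a circle. A torsion-free hyperbolic group with carpet or circle boundary has negative Euler characteristic.

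## 2. The Rips construction

Let $Q=\langle X\mid\mathcal R\rangle$ be a finite presentation with $|X|\ge2$ whose relators are nonempty reduced words. Take new letters $a,b,c$ and form two families of words.

**(I)** For each $p\in\mathcal R$, and each $p=x^{\eta}dx^{-\eta}$ with $x\in X$, $d\in\{a,b\}$ and $\eta=\pm1$, take a word
$$p\,a\,b^{e_1}a\,b^{e_2}a\cdots b^{e_{100}}a .$$

**(II)** For each $\eta=\pm1$ and each pair $(g,d)$ among $(a,c)$, $(b,c)$, $(ab,c)$, $(c,a)$, $(bc,a)$, $(ca,b)$, take a word
$$\prod_{j=1}^{50} g^{e_{2j-1}}\,d\,g^{\eta e_{2j}}\,d^{-1}.$$

Choose the exponents $e_j$, over all these words, to be distinct integers in $[\ell,2\ell]$. Here $\ell$ is large enough to allow this, and $\ell>|p|+10$ for every $p$.

Call the displayed powers *blocks*. A subword of length at least $\ell$ and period at most two lies inside a block. So a block, together with its two neighbouring letters, occurs only once among the cyclic words and their inverses. Hence pieces have length less than $10\ell$, while every word has length at least $100\ell$. The two families together therefore satisfy $C'(1/6)$, and no word is a proper power.

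Such a presentation is aspherical and defines a torsion-free hyperbolic group [LS]. The group is virtually special by Wise [Wi] and Agol [Ag].

The *Rips group* of the presentation is
$$H=\langle X,a,b\mid \text{(I)}\rangle .$$
The subgroup $N=\langle a,b\rangle$ is normal, and is the kernel of a surjection $\pi\colon H\to Q$. We have
$$\chi(H)=3|X|+|\mathcal R|-1>1,$$
so $H$ is non-elementary. Also $N\neq1$ by Greendlinger's lemma. As an infinite normal subgroup of $H$, it is not virtually cyclic.

Family (II) is used only in §6.

## 3. An undecidable orientation problem

A tuple $k_1,\dots,k_m$ in a group $H$ defines a graph $\Gamma$ with vertex set $H$ and an edge $(h,i)$ from $h$ to $hk_i$. The group $H$ acts freely on $\Gamma$ on the left. The components of $\Gamma$ are the left cosets of $K=\langle k_1,\dots,k_m\rangle$.

A *signing* is a function $\varepsilon$ from the edges of $\Gamma$ to $\mathbb F_2$. It is *balanced* by a function $f\colon H\to\mathbb F_2$ if
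$$\varepsilon(h,i)=f(h)+f(hk_i)\qquad\text{for all }h,i.$$
It is *frustrated* if every component contains a closed path of total sign $1$.

**Proposition 3.1.** *There are a Rips group $H$ and nontrivial elements $k_1,\dots,k_m\in H$, with $N\le K$ and $[H:K]=\infty$, for which the following holds. From $n$ one can compute a finite-index subgroup $H_n\le H$ containing $N$, and an $H_n$-invariant signing $\varepsilon_n$, such that:*

- *(a) if $n\in S$, then $\varepsilon_n$ is frustrated;*
- *(b) if $n\notin S$, then $\varepsilon_n$ is balanced;*
- *(c) if $n\in S'$, then $\varepsilon_n$ is balanced by a function invariant under a finite-index subgroup of $H_n$.*

We first encode $S$ and $S'$ in a ring.

**Lemma 3.2.** *There are a finitely presented unital $\mathbb F_2$-algebra $R$ and elements $u,y,v\in R$ such that:*

- *if $n\in S$, then $uy^nv=0$;*
- *if $n\notin S$, there is a linear map $\lambda_n\colon R\to\mathbb F_2$ with $\lambda_n(uy^jv)=\delta_{jn}$ for all $j\geq0$;*
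- *if $n\in S'$, then $\lambda_n$ factors through a finite quotient ring of $R$.*

*Proof.* Take a deterministic counter machine, with $r$ counters and initial state $u$, that behaves as follows on input $(n,0,\dots,0)$. It halts in a state $q_{\rm acc}$ if and only if $n\in S$, and it halts in another state if $n\in S'$. Each non-halting state has either one increment instruction, or a decrement instruction and a zero-test instruction for the same counter.

Define a monoid $\Pi$ as follows. Its generators are the states, letters $y_i,z_i$ for $1\le i\le r$, and a letter $t_j$ for each instruction $j$. Letters from different alphabets among $\{y_1,z_1\},\dots,\{y_r,z_r\},\{t_j\}_j$ commute. An instruction $j$ from state $q$ to state $q'$ gives the relation
$$q=q'y_it_j,\qquad qy_i=q't_j,\qquad\text{or}\qquad qz_i=q'z_it_j,$$
according as it increments counter $i$, decrements it, or finds it to be zero.

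Encode a configuration with its history by the word
$$q\,y_1^{n_1}z_1\cdots y_r^{n_r}z_r\,\omega,$$
up to commutations, where $\omega$ is a word in the $t_j$. Put $y=y_1$ and $v=z_1\cdots z_r$. Then $uy^nv$ encodes the initial configuration with empty history.

Applying an instruction relation from left to right performs the next step of the machine and prefixes $t_j$ to $\omega$. Applying it from right to left requires $\omega$ to begin with $t_j$, and undoes that step. So the words equal to $uy^nv$ in $\Pi$ are exactly the encodings of the stages of the run on input $n$. Only the initial stage has empty history, so the elements $uy^nv$ of $\Pi$ are distinct.

Let $R=\mathbb F_2[\Pi]/(q_{\rm acc})$. If $n\in S$, then $uy^nv=0$ in $R$.

If $n\notin S$, no word for $uy^nv$ contains $q_{\rm acc}$. The coefficient of $uy^nv$ then descends from $\mathbb F_2[\Pi]$ to the required map $\lambda_n$ on $R$.

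If $n\in S'$, the run is finite, so the words for $uy^nv$ have bounded length. Then $\lambda_n$ kills the ideal spanned by all sufficiently long words, and the quotient by this ideal is finite. ∎

*Proof of Proposition 3.1.* The Steinberg group $\mathrm{St}_d(R)$ has generators $x_{ij}(r)$, for $1\le i\ne j\le d$ and $r\in R$. Its relations are
$$x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\neq l),$$
together with $[x_{ij}(r),x_{pq}(s)]=1$ for $j\ne p$ and $i\ne q$. It maps to $\mathrm{GL}_d(R)$ by elementary matrices. By Krstić–McCool [KM, Theorem 3], it is finitely presented when $R$ is a finitely presented ring and $d\ge4$.

**Step 1: the group.** The group
$$Q=\mathrm{St}_5(R)\times\mathrm{St}_4(\mathbb F_2[y])$$
is therefore finitely presented. For $g\in Q$, let $\mu(g)\in\mathrm{GL}_5(R)$ and $\nu(g)\in\mathrm{GL}_4(\mathbb F_2[y])$ be the two associated matrices. Put
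$$\alpha_1=(x_{25}(v),1),\qquad \alpha_2=(x_{12}(u),x_{12}(1)).$$
Let $\alpha_3,\dots,\alpha_{14}$ be the elements $(x_{ij}(r),x_{ij}(r))$ with $i\neq j$ in $\{2,3,4\}$ and $r\in\{1,y\}$. Each $\alpha_i$ has square $1$. Let $A$ be the subgroup they generate. It has infinite index, since $\nu(A)$ fixes the first basis vector, whose $\nu(Q)$-orbit is infinite.

For $g\in A$, induction on word length gives
$$\mu(g)_{11}=\nu(g)_{11}=1,\qquad \mu(g)_{1j}=u\,\nu(g)_{1j}\quad(j=2,3,4).$$
Consequently
$$\mu(g\alpha_1)_{15}=\mu(g)_{15}+u\,\nu(g)_{12}\,v,\qquad \mu(g\alpha_i)_{15}=\mu(g)_{15}\quad(i>1).\tag{1}$$

**Step 2: the signing.** Consider the graph on $Q$ defined by the $\alpha_i$. For $g\in A$, let $\bar\varepsilon_n(g,1)$ be the coefficient of $y^n$ in $\nu(g)_{12}$, and let $\bar\varepsilon_n(g,i)=0$ for $i>1$.

Let $Q_n$ be the kernel of $\nu$ modulo $y^{n+1}$. It is a normal subgroup of finite index. Choose representatives $t$ for the left cosets of $Q_nA$ in $Q$, and set
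$$\bar\varepsilon_n(tqg,i)=\bar\varepsilon_n(g,i)\qquad(q\in Q_n,\ g\in A).$$
This is well defined and $Q_n$-invariant. It is computable from $n$, because the whole calculation takes place in a finite matrix group. Every component has the form $tqA$, and left multiplication by $tq$ is a sign-preserving isomorphism from $A$ to that component.

**Step 3: the case $n\in S$.** The relations
$$[x_{12}(s),x_{23}(y)]=x_{13}(sy),\qquad [x_{13}(s),x_{32}(1)]=x_{12}(s)$$
show that $g_n=(x_{12}(uy^n),x_{12}(y^n))$ is a word in $\alpha_2,\dots,\alpha_{14}$. We have
$$g_n\alpha_1g_n\alpha_1=(x_{15}(uy^nv),1)=1.$$
The corresponding closed path has exactly two $\alpha_1$-edges. They start at $g_n$ and at $g_n\alpha_1g_n$, where $\nu_{12}$ equals $y^n$ and $0$ respectively. The total sign is $1$, so $\bar\varepsilon_n$ is frustrated.

**Step 4: the case $n\notin S$.** By (1), the function $f(g)=\lambda_n(\mu(g)_{15})$ balances $\bar\varepsilon_n$ on $A$.

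Choose a normal subgroup $Q'\le Q_n$ of $Q$ such that $f(g)$ depends only on $gQ'$. We can always take $Q'=1$. If $n\in S'$, Lemma 3.2 lets us take $Q'$ of finite index. For each left coset of $Q'A$ choose a representative of the form $tq$, and put
$$f(tqq'g)=f(g)\qquad(q'\in Q',\ g\in A).$$
This function is $Q'$-invariant and balances $\bar\varepsilon_n$ on all of $Q$.

**Step 5: lifting.** Let $H$ be the Rips group of a finite presentation of $Q$. Let $k_1,\dots,k_{14}$ be nontrivial lifts of the $\alpha_i$, and put $k_{15}=a$ and $k_{16}=b$. Then $K=\pi^{-1}(A)$. Define $H_n=\pi^{-1}(Q_n)$. Set $\varepsilon_n(h,i)=\bar\varepsilon_n(\pi h,i)$ for $i\le14$, and $\varepsilon_n(h,i)=0$ for $i=15,16$.

Balancing functions pull back along $\pi$, which gives (b) and (c). A closed path of sign $1$ in $Q$ lifts to a path whose endpoints differ by an element of $N$. We can close the lift using $a$-edges and $b$-edges, which have sign $0$. This gives (a). ∎

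## 4. From signings to hyperbolic groups

In this section $H$ is any Rips group, and $k_1,\dots,k_m$ are nontrivial elements generating a subgroup $K\geq N$. The signing $\varepsilon$ is invariant under a finite-index subgroup $H'\le H$ containing $N$.

### 4.1. The complex

Remove $2m+1$ small open round discs, centred on the equator, from an oriented sphere. Let $\tau$ be the reflection in the equator. Call the boundary circles $C_0,C_1^\pm,\dots,C_m^\pm$. Parametrise each by $\mathbb R/\mathbb Z$ so that $\tau$ acts as $\theta\mapsto-\theta$. The parametrisation of $C_i^+$ is to agree with the boundary orientation, and that of $C_i^-$ is to oppose it.

Identify $\theta$ with $\theta+\frac13$ on $C_0$, and call the result $P$. The involution $\tau$ descends to $P$, and $\chi(P)=1-2m$. We call the circles $C_i^\pm$ *ports*.

Fix a $\tau$-invariant triangulation of $P$ in which all ports carry the same regular subdivision of $\mathbb R/\mathbb Z$. After a barycentric subdivision, the union of the ports is a full subcomplex.

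Take a copy $P_h$ of $P$ for each $h\in H$. Glue the port $C_i^+$ of $P_h$ to the port $C_i^-$ of $P_{hk_i}$ by
$$\theta\longmapsto(-1)^{\varepsilon(h,i)}\theta .$$
Since $k_i\neq1$ and the union of the ports is full, the result is a simplicial complex.

Now apply Dranishnikov's subdivision [Dr], which cuts each triangle into ten. Its vertices are the old vertices $x$, the midpoints of the old edges $e$, and an interior point $(x,t)$ for each corner $x$ of each old triangle $t$. The adjacencies are
$$x\sim e\ \ (x\in e),\qquad x\sim(x,t),\qquad e\sim(x,t)\ \ (x\in e\subset t),\qquad (x,t)\sim(x',t).$$
Call the resulting complex $L=L_\varepsilon$, and its vertex set $V$. It is two-dimensional and locally finite, and has the following properties.

**(L1)** *$L$ is flag and has no induced 4-cycle.* Every clique of size at least three contains a vertex $(x,t)$, whose neighbours span an induced pentagon. The adjacency list also shows that the common neighbours of two non-adjacent vertices form a clique.

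**(L2)** *$H'$ acts freely and cocompactly, and adjacent vertices lie in different orbits.* Each point lies in at most two pieces, so stabilisers are finite and hence trivial. Adjacent vertices either have different types or lie inside the same old triangle.

**(L3)** *Each vertex link is a circle, or a subdivided theta graph whose two branch points are not adjacent.* In particular, deleting a clique never disconnects a link, and every edge of $L$ lies in at least two triangles.

**(L4)** *There is an $H'$-equivariant map $L\to\Gamma$ inducing a bijection on components.* Send a collar of each port of $P_h$ to the corresponding half-edge, and send the rest of $P_h$ to $h$.

**Lemma 4.1.** *If $\varepsilon$ is frustrated, then $H^2_c(L;\mathbb Z)=0$. If $\varepsilon=0$, then $H_c^2(L;\mathbb Z)$ is a direct sum of copies of $\mathbb Z/3$, one for each component. In that case all positively oriented triangles in a component represent the same generator.*

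*Proof.* The group $H^2_c(L;\mathbb Z)$ is generated by the oriented triangles, with one relation for each edge. Orient the triangles of each piece using the orientation of the sphere. The interior edges of $P_h$ identify all its triangles with one class $\xi_h$. The edges in the image of $C_0$ give $3\xi_h=0$. The edges in the ports give
$$\xi_h=(-1)^{\varepsilon(h,i)}\xi_{hk_i}.$$
There are no other relations, which proves the claim for $\varepsilon=0$. A closed path of sign $1$ gives $\xi_h=-\xi_h$, and hence $\xi_h=0$, throughout its component. ∎

### 4.2. The group

Let $W$ be the right-angled Coxeter group generated by $V$: each generator is an involution, and adjacent generators commute. For a subset or subcomplex $Z$, write $W_Z$ for the subgroup generated by its vertices. Define
$$\widehat G=W\rtimes H',\qquad G=G(\varepsilon,H')=\ker\bigl(\kappa\colon\widehat G\to(\mathbb Z/2)^{V/H'}\bigr).$$
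Here $\kappa$ kills $H'$ and sends each $s\in V$ to the basis vector of its orbit. Thus $G$ has finite index in $\widehat G$ and contains $H'$.

Let $D$ be the Davis complex of $W$ [Da]. It is a three-dimensional CAT(0) cube complex with vertex set $W$. Its cubes of positive dimension are the cosets $wW_\sigma$, for simplices $\sigma$ of $L$. Edges are labelled by $V$, and the labels identify every vertex link with $L$.

The group $\widehat G$ acts cocompactly on $D$ by $(w_0h)\cdot w=w_0\,h(w)$. The vertex stabilisers are the conjugates of $H'$. By (L2), the stabiliser of the cube $W_\sigma$ is the finite group $W_\sigma$, and $\kappa$ is injective on it. So $G$ acts freely on the cubes of positive dimension.

**Lemma 4.2.** *The group $G$ is torsion-free, hyperbolic and virtually special, and $\chi(G)>0$. The subgroup $H'$ is quasiconvex. A finite presentation of $G$ can be computed from $H$, the $k_i$, $H'$ and $\varepsilon$.*

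*Proof.* *Torsion.* An element of finite order in $\widehat G$ lies in $W$, so it is conjugate into some $W_\sigma$. Hence $G$ is torsion-free.

*The graph $D^{(1)}$ is hyperbolic.* Consider two edge geodesics from $1$ to $w$, with vertices $p,p'$ on them at equal distance from $1$. Let $o$ be the median of $1,p,p'$. Every hyperplane separating $o$ from $p$ crosses every hyperplane separating $o$ from $p'$, because the four quadrants contain $1,p,p',w$. Crossing hyperplanes have adjacent labels.

Suppose $d(o,p)=d(o,p')\geq4$. Cliques have at most three vertices, so each of the two reduced words from $o$ contains two distinct non-adjacent letters. These four letters form an induced 4-cycle, contrary to (L1). Hence $d(p,p')\le6$.

Now compare each side of a geodesic triangle with the geodesic through the median of its three corners. The triangle is uniformly close to a tripod, so $D^{(1)}$ is hyperbolic.

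*The graph $D^{(1)}$ is fine.* This means that each edge lies in only finitely many embedded circuits of any given length. The set $Z$ of labels on an embedded circuit spans a connected subgraph of $L$. Otherwise $W_Z$ is a free product, and the normal form theorem gives a proper closed subpath. Since $L$ is locally finite, fineness follows.

So $\widehat G$ acts on a fine hyperbolic graph with finite edge stabilisers and finitely many edge orbits. By Bowditch's definition [Bo2], it is hyperbolic relative to $H'$. Since $H'$ is hyperbolic, $\widehat G$ is hyperbolic and $H'$ is quasiconvex [Os].

*Specialness.* A hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilisers is virtually special [GM, Theorem D]. This applies to the action of $G$ on $D$.

*Euler characteristic.* Let $f_i$ be the number of $H'$-orbits of $i$-simplices of $L$. Counting orbits of cubes gives
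$$\frac{\chi(G)}{[\widehat G:G]}=\chi(H')-\frac{f_0}2+\frac{f_1}4-\frac{f_2}8=\chi(H')-\frac{\chi(L/H')}2+\frac{3f_2-2f_1}8 .$$
We have $\chi(H')>0$ and $\chi(L/H')=[H:H'](1-2m)<0$. Also $3f_2\ge2f_1$ by (L3). So $\chi(G)>0$.

*Presentation.* To present $\widehat G$, add to a presentation of $H'$ one involution for each vertex orbit and one commutation relation for each edge orbit. These data are computable. Presentations of the finite-index subgroups $H'\le H$ and $G\le\widehat G$ come from the Reidemeister–Schreier process. ∎

**Lemma 4.3.** *Let $\Lambda$ be a component of $L$. In any action of $W_\Lambda$ on a tree with virtually cyclic edge stabilisers, there is a unique fixed vertex. The group $\widehat G$ does not split over a virtually cyclic subgroup. In particular, $G$ is one-ended.*

*Proof.* An induced cycle of length at least five generates a cocompact Fuchsian reflection group, which is not virtually cyclic.

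We first show that no vertex set $Z$ with $W_Z$ virtually cyclic disconnects the graph $\Lambda^{(1)}$. Such a set is finite, so we may suppose it is a minimal disconnecting set. Each $s\in Z$ then has neighbours in two components of the complement. Thus $Z$ disconnects the link of $s$, and by (L3) the neighbours of $s$ in $Z$ do not form a clique. By Dirac's theorem, every nonempty finite chordal graph has a vertex whose neighbours form a clique. So $Z$ contains an induced cycle of length at least four, hence at least five. This contradicts the assumption on $W_Z$.

Now let $W_\Lambda$ act on a tree as stated. Each generator $s$ has a nonempty fixed subtree $T_s$, and the subtrees of adjacent generators meet. Suppose $T_s\cap T_{s'}=\emptyset$, and choose an edge $e$ on the segment between these subtrees. Every path from $s$ to $s'$ in $\Lambda$ contains a generator fixing $e$. So the generators fixing $e$ disconnect $\Lambda^{(1)}$, which is impossible.

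The subtrees $T_s$ therefore meet pairwise. By the Helly property, any finite set of generators has a common fixed vertex. A shortest cycle $C$ in a vertex link is induced in $L$ and has length at least five, so $W_C$ fixes exactly one vertex $x_\Lambda$. Considering $C\cup\{s\}$ shows that every generator $s$ fixes $x_\Lambda$.

Finally, let $\widehat G$ act on such a tree. Since $N$ is normal in $H$ and lies in $K$, it preserves every component $\Lambda$. So it normalises every $W_\Lambda$ and fixes every $x_\Lambda$. As $N$ is not virtually cyclic, these vertices all coincide. The group $H'$ permutes them, so $\widehat G$ has a fixed vertex. One-endedness follows from Stallings's theorem. ∎

**Lemma 4.4.** *We have $\operatorname{cd}G\le3$. If $\varepsilon$ is frustrated, then $\operatorname{cd}G=2$. If $\varepsilon=0$, then $H^3(G;\mathbb ZG)$ is the permutation module over $\mathbb F_3$ on the set of cosets $wW_\Lambda$, where $w\in W$ and $\Lambda$ ranges over the components of $L$.*

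*Proof.* We use equivariant (Borel) cohomology with coefficients in $\mathbb ZG$; see [Br, Chapters VII–VIII]. Since $D$ is contractible, $H_G^*(D)=H^*(G;\mathbb ZG)$.

Let $U$ be an invariant union of small disjoint cone neighbourhoods of the vertices of $D$. Vertex stabilisers have cohomological dimension at most two, so $H_G^i(U)=0$ for $i\ge3$.

The relative chain complex $C_*(D,D^{(0)})$ consists of finitely generated free $\mathbb ZG$-modules. So $H^*_G(D,U)$ is computed by finitely supported cochains. It vanishes above degree three, and
$$H_G^3(D,U)=\mathcal M:=\operatorname{coker}\bigl(C^2_c(D)\to C^3_c(D)\bigr).$$
Thus $H^i(G;\mathbb ZG)=0$ for $i>3$, and there is an exact sequence
$$H^2_G(U)\longrightarrow\mathcal M\longrightarrow H^3(G;\mathbb ZG)\longrightarrow0.$$

By excision and naturality, the first map factors through the restriction $H^2_G(U)\to H^2_G(\partial U)$. On each vertex orbit this restriction has the form $H^2_{H'}(\mathrm{pt})\to H^2_{H'}(L)$. By (L4), it factors through $H^2_{H'}(\Gamma)$, which is zero because $H'$ acts freely on the graph $\Gamma$. Hence
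$$H^3(G;\mathbb ZG)\cong\mathcal M .$$

We now compute $\mathcal M$. An oriented triangle $\sigma$ orients the cube $wW_\sigma$, by ordering the edges that leave the corner $w$. Moving to an adjacent corner reverses this orientation. Let $[w,\sigma]$ be this oriented cube multiplied by $(-1)^{|w|}$. Then
$$[ws,\sigma]=[w,\sigma]\qquad(s\in\sigma).\tag{2}$$
Up to sign, the coboundary of the square $wW_e$ is $\sum_\sigma\langle\partial\sigma,e\rangle[w,\sigma]$. Therefore $\mathcal M$ is the quotient of $\bigoplus_{w\in W}H^2_c(L;\mathbb Z)$ by the relations (2).

A torsion-free hyperbolic group has a finite classifying space, so $\operatorname{cd}G$ is the largest $i$ with $H^i(G;\mathbb ZG)\neq0$. Hence $\operatorname{cd}G\le3$. If $\varepsilon$ is frustrated, then $\mathcal M=0$ by Lemma 4.1, so $\operatorname{cd}G\le2$. Equality holds because $G$ is one-ended and therefore not free.

If $\varepsilon=0$, Lemma 4.1 and (2) show that $\mathcal M$ is an $\mathbb F_3$-vector space with one basis vector for each coset $wW_\Lambda$. The action is
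$$w_0h\cdot[w,\sigma]=(-1)^{|w_0|}[w_0h(w),h\sigma].$$
For $w_0h\in G$ the length $|w_0|$ is even, so $G$ permutes this basis. ∎

**Lemma 4.5.** *If $\varepsilon$ is balanced by $f$, then $G(\varepsilon,H')$ and $G(0,H)$ act properly and cocompactly on the same connected locally finite graph. If $f$ is invariant under a finite-index subgroup $H''\le H'$, then the two groups are commensurable.*

*Proof.* Write $W(\varepsilon)$ for the Coxeter group of $L_\varepsilon$, and fix a finite generating set of $H$. Define a graph $Y_\varepsilon$ with vertex set $W(\varepsilon)\times H$ as follows. Join $(w,h)$ to $(w,hx)$ for each generator $x$ of $H$, and to $(ws,h)$ for each vertex $s$ of $L_\varepsilon$ lying in $P_h$.

This graph is connected and locally finite. The group $W(\varepsilon)\rtimes H'$ acts on it by
$$w_0h_0\cdot(w,h)=(w_0h_0(w),\,h_0h).$$
The action is free on vertices, with $[H:H']$ vertex orbits.

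Apply $\tau^{f(h)}$ to each piece $P_h$. The equation $\varepsilon(h,i)=f(h)+f(hk_i)$ says exactly that these maps respect the gluings. They define a simplicial isomorphism $\phi\colon L_\varepsilon\to L_0$ taking each $P_h$ to $P_h$. It induces an isomorphism $\phi\colon W(\varepsilon)\to W(0)$, and $(w,h)\mapsto(\phi(w),h)$ is a graph isomorphism $Y_\varepsilon\to Y_0$. This proves the first claim.

If $f$ is $H''$-invariant, then $\phi$ is $H''$-equivariant. Hence $W(\varepsilon)\rtimes H''\cong W(0)\rtimes H''$, which proves the second claim. ∎

## 5. Proof of Theorem A

Take the data of Proposition 3.1, and put
$$G_*=G(0,H),\qquad G_n=G(\varepsilon_n,H_n).$$
By Lemmas 4.2 and 4.3, these groups are torsion-free, one-ended, hyperbolic and virtually special, and their presentations are computable. Parts 3 and 4 follow from Proposition 3.1(b),(c) and Lemma 4.5.

Let $n\in S$. Then $\varepsilon_n$ is frustrated, so $\operatorname{cd}G_n=2$ by Lemma 4.4, and $\dim\partial G_n=1$. By Lemma 4.3, the finite-index overgroup $\widehat G_n$ does not split over a virtually cyclic subgroup. Their common boundary is therefore a Menger curve, a carpet or a circle. Since $\chi(G_n)>0$, it is the Menger curve. This proves part 2.

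By Lemma 4.4, the module $\mathcal M=H^3(G_*;\mathbb ZG_*)$ is nonzero and $\operatorname{cd}G_*=3$. With the Bestvina–Mess theorem, this gives the first sentence of part 1.

It remains to show that $H^2(G_*;\mathbb ZG_*)$ is not finitely generated. Suppose that it is. Dualise a length-three resolution of $\mathbb Z$ by finitely generated projective modules, obtaining a complex $F^0\to F^1\to F^2\to F^3$. The kernel of $F^2\to F^3$ is then finitely generated, and its cokernel is $\mathcal M$. So $\mathcal M$ has type $FP_2$, and $H_2(G_*;\mathcal M)$ is a finitely generated abelian group.

Let $\Lambda$ be the component containing $P_1$. The stabiliser in $G_*$ of the coset $W_\Lambda$ is $J=(W_\Lambda\cap G_*)\rtimes K$. By Lemma 4.4 and Shapiro's lemma, $H_2(J;\mathbb F_3)$ is a direct summand of $H_2(G_*;\mathcal M)$. Since $J$ retracts onto $K$, it follows that $H_2(K;\mathbb F_3)$ is finite.

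Consider the cover of the presentation complex of $H$ corresponding to $K$. It is an aspherical 2-complex with infinitely many vertices. Because $N\le K$ is normal in $H$, all its $a$-edges and $b$-edges are loops.

For $x\in X$, each $x$-edge lies in four 2-cells coming from the relators with $p=x^{\eta}dx^{-\eta}$. Their cellular boundaries involve only the $a$-loops and $b$-loops at the endpoints of that edge. Fix distinct $x_1,x_2\in X$. At any vertex, the outgoing $x_1$-edge and $x_2$-edge give eight 2-cells whose boundaries lie in the span of at most six loops. These cells therefore support a nonzero 2-cycle over $\mathbb F_3$.

Different vertices give cycles with no 2-cell in common. So $H_2(K;\mathbb F_3)$ is infinite, a contradiction. ∎

## 6. Proof of Theorem C

### 6.1. Splittings

Given a finite presentation of a group $Q$, let $H$ be its Rips group, and put
$$E=\langle X,a,b,c\mid\text{(I)},\text{(II)}\rangle,\qquad B=\langle a,b,c\rangle\le E .$$
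By §2, $E$ is torsion-free, hyperbolic and virtually special.

**Lemma 6.1.** *The group $H$ embeds in $E$ as a quasiconvex subgroup, and $E=H*_NB$ with $B\neq N$.*

*Proof.* A subword of a type (II) cyclic word containing at most one letter $c^{\pm1}$ has length less than $10\ell$. Let $w$ be a geodesic word in $H$. Then neither $w$ nor $c^{-1}w$ contains more than half of a relator of $E$. By Greendlinger's lemma, $H$ embeds in $E$ and $c\notin H$.

Take a reduced diagram between $w$ and an $E$-geodesic with the same endpoints. A reduced $C'(1/6)$ disc diagram is a point, a single cell or a ladder, or it has at least three spurs or shells [MW, Theorem 9.4]. The outer path of a shell is more than half of a relator. So spurs and shells can occur only at the two endpoints of $w$. The two paths are therefore within one relator length of each other, and $H$ is quasiconvex.

The words (II) lie in $N*\langle c\rangle$. So $E$ is the pushout of $H$ and $(N*\langle c\rangle)/\langle\!\langle\text{(II)}\rangle\!\rangle$ over $N$. Since $N$ embeds in $E$, this pushout is an amalgam, and its second factor is $B$. Finally, $c\in B\setminus N$. ∎

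**Lemma 6.2.** *Every action of $B$ on a tree has a fixed vertex. The group $E$ is one-ended.*

*Proof.* Let $(g,d)$ be a pair from (II), and suppose $g$ acts hyperbolically. Then so does $g'=dgd^{-1}$.

If their axes share no edge, then $g$ and $g'$ freely generate a free group by ping-pong. This contradicts (II). If the axes share an edge, choose $\eta=\pm1$ so that $g$ and $(g')^\eta$ translate across it in the same direction. Both then map the forward half-tree properly into itself, and so does every nonempty positive word in them. This again contradicts (II).

Hence $a,b,c,ab,bc,ca$ are all elliptic, and $B$ fixes a vertex by Serre's lemma [Ser, I.6.5].

Suppose $E$ acts on a tree with finite edge stabilisers. A vertex fixed by $B$ is the unique vertex fixed by the infinite group $N$, so $H$ fixes it too. Thus $E$ does not split over a finite subgroup, and it is one-ended. ∎

**Proposition 6.3.** *The following are equivalent:*

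- *(i) $Q$ has a proper subgroup of finite index;*
- *(ii) $H$ is associated with a splitting of $E$;*
- *(iii) $E$ splits over a quasiconvex subgroup.*

*Proof.* Assume (i), and let $H'<H$ be the preimage of such a subgroup. Then
$$E=H*_{H'}(H'*_NB)$$
is a nontrivial splitting, which gives (ii). Since $H$ is quasiconvex, (ii) implies (iii).

Assume (iii). By Lemma 6.2, $B$ fixes a vertex $x$ of the Bass–Serre tree. Since the edge groups are quasiconvex, so is the vertex group $E_x$ [Bo1, Proposition 1.2]. Hence $E_x\cap H$ is quasiconvex in $H$. It contains the infinite normal subgroup $N$, so its limit set is all of $\partial H$, and it has finite index in $H$ [KS]. It is a proper subgroup, since otherwise $E=\langle H,B\rangle$ would fix $x$. Its image in $Q$ gives (i). ∎

Bridson and Wilton proved that (i) is undecidable for finite presentations [BW, Theorem A]. Parts 1 and 2 of Theorem C follow.

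### 6.2. Filtered ends

We use the Kropholler–Roller definition [KR]. A subset of $G$ is *$H$-finite* if it lies in finitely many cosets $Hg$. Consider the subsets $Y\subset G$ such that $Y\triangle Yg$ is $H$-finite for every $g\in G$. Modulo the $H$-finite sets, they form an $\mathbb F_2$-vector space of dimension $\tilde e(G,H)$. This number is unchanged on passing to a finite-index subgroup of $G$ containing $H$.

Given $Q$, apply §4 to its Rips group with $(k_1,k_2)=(a,b)$, $\varepsilon=0$ and $H'=H$. The components of $L$ then correspond to the elements of $Q$. We compute $\tilde e(G,H)=\tilde e(\widehat G,H)$ in two cases.

**If $Q$ is infinite, then $\tilde e=\infty$.** The group $W$ is the free product of the infinitely many groups $W_\Lambda$. Let $Y_\Lambda$ be the set of elements $wh$ such that the normal form of $w$ begins with a syllable in $W_\Lambda$. This set is invariant under right multiplication by $H$, and $Y_\Lambda\triangle Y_\Lambda s\subset H\cup Hs$ for $s\in V$. The sets $Y_\Lambda$ are disjoint and none is $H$-finite, so they are linearly independent.

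**If $Q$ is trivial, then $\tilde e=1$.** Now $L$ is connected. By Lemma 4.3, $W$ fixes a vertex in every action on a tree with finite edge stabilisers. By [DD, IV.6.10], every almost invariant subset of $W$ is therefore finite or cofinite.

Let $Y\subset\widehat G$ satisfy $Y\triangle Yg\subset HF_g$ for each $g$, where $F_g\subset W$ is finite. For $h\in H$, put $Y_h=\{w\in W:hw\in Y\}$. Then
$$Y_h\triangle Y_hg\subset F_g\quad(g\in W),\qquad Y_{hx}\triangle x^{-1}Y_hx\subset F_x\quad(x\in H).$$
By the first inclusion, each $Y_h$ is finite or cofinite. By the second, the same alternative holds for every $h$. Replacing $Y$ by its complement if necessary, we may assume that every $Y_h$ is finite.

Fix $g\in W$ of infinite order. The map $Z\mapsto Z\triangle Zg$ is injective on finite subsets of $W$, and it sends each $Y_h$ to a subset of $F_g$. So there are only finitely many distinct sets $Y_h$, and $Y$ is $H$-finite. Hence $\tilde e=1$.

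By the Adian–Rabin theorem, triviality of a finitely presented group is undecidable. Replacing $Q$ by $Q*Q$, we may assume that $Q$ is trivial or infinite. This proves part 3 of Theorem C. ∎
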